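\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E\,}
\renewcommand{\P}{\mathbf P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hs}[1]{\|#1\|_{\rm HS}}

\begin{document}
\title{Optimal reverse inequalities for quermassintegrals\\ and Minkowski sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every convex body has one position in which all of its intrinsic volumes are dominated by those of the simplex, up to a factor $C^{\min(k,n-k)}$. From this we obtain a reverse Brunn--Minkowski inequality with leading constant one, for any number of bodies of any sizes, whose error term has optimal order. We also find the order of the largest affine quermassintegral in every dimension and codimension, which answers a question of Dafnis and Paouris in the negative. The main analytic estimate gives a reverse entropy inequality that needs no independence.
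\end{abstract}

\section{Introduction}

Let $B$ be the Euclidean unit ball of $\R^n$, $n\ge2$, and let $\kappa_n=|B|$ be its volume. The intrinsic volumes of a convex body $K$ are defined by Steiner's formula $|K+tB|=\sum_j\kappa_jV_{n-j}(K)t^j$. For the unit cube, $V_k=\binom nk$. A body is in \emph{isotropic position} if its uniform distribution is centered and has a scalar covariance matrix. Every body has a volume-preserving affine image in this position. The letters $c,C$ stand for positive universal constants.

\begin{theorem}\label{t1}
If $K$ has volume one and is in isotropic position, then for $1\le k\le n/2$,
\begin{equation}\label{main}
V_k(K)\le\binom nk\Big(C\log\frac{en}k\Big)^{k/2},\qquad V_{n-k}(K)\le C^k\binom nk .
\end{equation}
Every simplex $\Delta$ of volume one satisfies the opposite inequalities, with $c$ in place of $C$. In particular, $V_k(K)\le C^{\min(k,n-k)}V_k(\Delta)$ for all $k$.
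\end{theorem}

By the Alexandrov inequalities, the ball minimizes every $V_k$ among bodies of given volume. Theorem~\ref{t1} reverses this whole family at once. Up to constants, the index $n-1$ corresponds to Ball's reverse isoperimetric inequality \cite{Ball}, the middle indices to Milman's $M$-position \cite{Mil}, and the index $1$ to the reverse Urysohn inequality.

The Brunn--Minkowski inequality says that $|\sum K_i|^{1/n}\ge\sum|K_i|^{1/n}$. Milman \cite{Mil} reversed it for two bodies, up to a constant factor, and Bobkov and Madiman \cite{BM} did the same for the entropy power inequality. The next result describes how that factor depends on the number of bodies and on their sizes.

\begin{theorem}\label{t2}
Let $K_1,\dots,K_m$ be in isotropic position, with $K_1$ of largest volume. Put
\[
a=\sum_i|K_i|^{1/n},\qquad\lambda_i=|K_i|^{1/n}/a,\qquad w=\sum_{i\ge2}\lambda_i\sqrt{\log(e/\lambda_i)}.
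\]
Then
\begin{equation}\label{many}
|K_1+\dots+K_m|^{1/n}\le Ca\,(1+w)\le C'a\sqrt{\log(em)} .
\end{equation}
Moreover, for independent uniformly distributed rotations $U_i$,
\begin{equation}\label{one}
\big(\E|U_1K_1+\dots+U_mK_m|\big)^{1/n}\le a\,\big(1+C(w^{2/3}+w)\big).
\end{equation}
\end{theorem}

In particular, some rotations satisfy \eqref{one}. For this average, neither $w^{2/3}$ nor $\sqrt{\log m}$ can be improved by any choice of positions (Remark~1).

There is also a version of the problem in which no position is chosen. Lutwak's affine quermassintegrals, normalized as
\[
\Phi_k(K)=|K|^{-1/n}\Big(\int|P_FK|^{-n}\,dF\Big)^{-1/(kn)},
\]
are affine invariants \cite{Gr}. Here $P_F$ is the orthogonal projection and $dF$ is the Haar probability measure on $k$-dimensional subspaces. Ellipsoids minimize $\Phi_k$ \cite{MY}, with a value of order $\sqrt{n/k}$. Dafnis and Paouris \cite{DP} asked whether every body has $\Phi_k$ of this order, and proved $\Phi_k\le C\sqrt{n/k}\,\log n$; see also \cite{CGS}.

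\begin{theorem}\label{t3}
For $1\le k<n$, put $\varphi_{n,k}=\sqrt{(n/k)\min\{k,\log(en/k)\}}$. Then $\Phi_k(K)\le C\varphi_{n,k}$ for every convex body $K$, and the cross-polytope satisfies $\Phi_k(B_1^n)\ge c\,\varphi_{n,k}$.
\end{theorem}

Thus the conjectured bound fails whenever both $k$ and $n/k$ tend to infinity.

The closest earlier results are the following. Pisier's regular $M$-ellipsoids \cite{Pis} give a power of $m$ in \eqref{many} for symmetric bodies. Recently, Bizeul \cite{Biz} obtained the optimal mean width bound in isotropic position, which is the case $k=1$ of the first inequality in \eqref{main}. Paouris and Pathak \cite{PP} obtained optimal mean width and covering estimates in a suitable position. The first inequality in \eqref{main}, and \eqref{many}, come from a local form of such mean width estimates and should be viewed as refinements of these works. To our knowledge, the logarithm-free second inequality in \eqref{main}, its consequence \eqref{one}, and Theorem~\ref{t3} are new. All three theorems determine orders of magnitude only. We do not prove that the simplex is an exact extremizer.

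Our main tool is Eldan's stochastic localization \cite{El}. We use the covariance potentials familiar from \cite{Guan,KL}, and a comparison of martingales with Gaussians of the kind used in \cite{EL,BK}. Two recent theorems are quoted. Call a random vector isotropic if it is centered with identity covariance. The slicing theorem of Klartag and Lehec \cite{KL} states that a body of volume one in isotropic position has covariance $L_K^2I$ with $L_K\le C$; the bound $L_K\ge c$ is classical. Letwin's theorem \cite{Let}, a special case of the KLS inequality \cite{BKL}, states that
\begin{equation}\label{quad}
\operatorname{Var}\ip{MZ}{Z}\le C_0\hs M^2
\end{equation}
for isotropic log-concave $Z$ and symmetric $M$. We take $C_0\ge1$. Standard facts from convex geometry may be found in \cite{AGM,Sch}.

\section{Intermediate results}

\subsection{A pairing property of bounded martingales}

Let $X$ be isotropic, with a compactly supported log-concave density $f$. Let $W$ be a Brownian motion in $\R^n$, and let $S_s$ be a bounded adapted process of symmetric matrices. Stochastic localization with control $S$ is the family of log-concave probability densities
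\[
p_s(x)\propto e^{\ip{\theta_s}x-\ip{Q_sx}x/2}f(x),\qquad d\theta_s=S_s^2a_s\,ds+S_s\,dW_s,\quad dQ_s=S_s^2\,ds,
\]
started at $\theta_0=0$, $Q_0=0$. Here $a_s$ and $A_s$ are the mean and covariance of $p_s$. One has \cite{El}
\[
dp_s(x)=p_s(x)\ip{x-a_s}{S_s\,dW_s},\qquad da_s=A_sS_s\,dW_s,\qquad
dA_s=\sum_kH_k\,dW_{s,k}-A_sS_s^2A_s\,ds,
\]
where $H_k=\int\ip{x-a_s}{S_se_k}\,(x-a_s)^{\otimes2}p_s(x)\,dx$. Since $\E p_s=f$, Jensen's inequality gives $\E V(a_s)\le\E V(X)$ for lower semicontinuous convex $V$.

Let $Z$ be the image of $p_s$ under $x\mapsto A_s^{-1/2}(x-a_s)$. Write $T(u)=\int\ip Zu\,Z^{\otimes2}$ for its third moment tensor, so that $H_k=A_s^{1/2}\,T(A_s^{1/2}S_se_k)\,A_s^{1/2}$. Since $\Tr(T(u)M)=\operatorname{Cov}(\ip Zu,\ip{MZ}Z)$, inequality \eqref{quad} gives
\begin{equation}\label{third}
\hs{T(u)}^2\le C_0|u|^2 .
\end{equation}

\begin{lemma}\label{pair}
Let $M_t=\int_0^t\Gamma_s\,dW_s$, where $\Gamma_s$ is adapted and symmetric with $\|\Gamma_s\|_{\rm op}\le1$. There is a random vector $\xi$, determined by the filtration at time $t$, such that $\E V(\xi)\le\E V(X)$ for all lower semicontinuous convex $V$, and
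\[
\E\ip{M_t}\xi\ge\frac c{\sqrt t}\,\E|M_t|^2 .
\]
\end{lemma}

\begin{proof}
For any control, It\^o's formula and \eqref{third} show that the drift of $\Tr A_s-n-\log\det A_s$ is
\[
\Tr\big(S_s^2(A_s-A_s^2)\big)+\tfrac12\sum_k\hs{T(A_s^{1/2}S_se_k)}^2
\le\Tr\Big(S_s^2\big((1+\tfrac{C_0}2)A_s-A_s^2\big)\Big)\le C_1\hs{S_s}^2,
\]
where $C_1=(1+C_0/2)^2/4$. This process is nonnegative and starts at zero. Also $(1-\alpha)_+^2\le2(\alpha-1-\log\alpha)$ for $\alpha>0$. Stopping and Fatou's lemma therefore give
\[
\E\hs{(I-A_s)_+}^2\le2C_1\int_0^s\E\hs{S_r}^2\,dr .
\]
Now take $S_s=\eta\Gamma_s$ with $\eta=(8C_1t)^{-1/2}$, and put $\xi=a_t$. Let $F=\E|M_t|^2=\int_0^t\E\hs{\Gamma_s}^2ds$. Using $\hs{\Gamma_s^2}\le\hs{\Gamma_s}$ and Cauchy--Schwarz,
\[
\E\ip{M_t}{a_t}=\eta\int_0^t\E\Tr(\Gamma_s^2A_s)\,ds
\ge\eta\Big(F-\sqrt F\,\sqrt{2C_1t\eta^2F}\Big)=\frac{\eta F}2.\qedhere
\]
\end{proof}

\subsection{Entropy and the Wills functional}

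Write $h(X)=-\int f\log f$. We need the bound of Bobkov and Madiman \cite[Theorem~2.3]{BM}: if $f=e^{-V}$ is log-concave, then $h(X)\le n+\inf V$.

\begin{proposition}\label{wills}
If $f$ is an isotropic log-concave density on $\R^n$, taken upper semicontinuous, then for every $\sigma>0$,
\[
\int_{\R^n}\sup_x\Big(f(x)\,e^{-|y-x|^2/2\sigma^2}\Big)\,dy\le e^{C\sigma n}.
\]
\end{proposition}

\begin{proof}
We may assume that $f=e^{-V}$ has compact support. Indeed, its normalized restrictions to large balls have covariance close to $I$. Making them isotropic changes $\sigma$ by a bounded factor, and monotone convergence applies.

Let $U(y)=\min_x\{V(x)+|y-x|^2/2\sigma^2\}$, with minimizer $\pi(y)$. The function $U$ is convex, $0\le D^2U\le\sigma^{-2}I$ almost everywhere, and $\nabla U(y)=(y-\pi(y))/\sigma^2$ is a subgradient of $V$ at $\pi(y)$. Let $Y$ have density proportional to $e^{-U}$, and put
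\[
J=\E|\nabla U(Y)|^2=\E\Tr D^2U(Y).
\]
Since $\partial_\sigma U=-\sigma|\nabla U|^2$, the derivative of $\log\int e^{-U}$ in $\sigma$ is $\sigma J$. This logarithm tends to $0$ as $\sigma\to0$. It thus suffices to show that $\sigma J\le Cn$.

Observe $Y$ through the process $\vartheta_s=sY+\beta_s$, where $\beta$ is an independent Brownian motion, and let $\mathcal F_s$ be the filtration of $\vartheta$. The conditional density of $Y$ is proportional to $\exp(\ip{\vartheta_s}y-s|y|^2/2-U(y))$. Denote its mean and covariance by $m_s$ and $\Sigma_s$. The Brascamp--Lieb variance inequality gives $0\le s\Sigma_s\le I$. The innovation $W_s=\vartheta_s-\int_0^sm_r\,dr$ is a Brownian motion, and $dm_s=\Sigma_s\,dW_s$. Integrating by parts under the conditional density,
\[
M_t:=\E[\nabla U(Y)\mid\mathcal F_t]=\vartheta_t-tm_t=\int_0^t(I-s\Sigma_s)\,dW_s .
\]
Fix $t=2/\sigma^2$. The Brascamp--Lieb inequality, applied to each coordinate of $\nabla U$, gives
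\[
\E|\nabla U(Y)-M_t|^2\le\frac1t\,\E\hs{D^2U(Y)}^2\le\frac J{t\sigma^2}=\frac J2 .
\]
Hence $\E|M_t|^2\ge J/2$.

Apply Lemma~\ref{pair} to $M_t$ and to the original density $f$. It yields an $\mathcal F_t$-measurable $\xi$ with $\E V(\xi)\le h(X)$ and
\[
c\,\sigma J\le\E\ip{M_t}\xi=\E\ip{\nabla U(Y)}\xi
\le\E V(\xi)-\E V(\pi(Y))+\E\ip{\nabla U(Y)}{\pi(Y)} .
\]
The last step is the subgradient inequality. The first two terms on the right contribute at most $h(X)-\inf V\le n$. The third equals $\E\ip{\nabla U(Y)}Y-\sigma^2J=n-\sigma^2J$. So $c\,\sigma J\le2n$.
\end{proof}

\begin{corollary}\label{ent}
Let $X$ be isotropic and log-concave. Let $Y$ be any random vector, possibly dependent on $X$, with $\E|Y|^2\le\varepsilon^2n$. Then
\[
h(X+Y)\le h(X)+Cn\,\varepsilon^{2/3}.
\]
\end{corollary}

\begin{proof}
With $U$ as above, Gibbs' inequality gives
\[
h(X+Y)\le\E U(X+Y)+\log\int e^{-U}\le h(X)+\frac{\varepsilon^2n}{2\sigma^2}+C\sigma n .
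\]
Take $\sigma=\varepsilon^{2/3}$.
\end{proof}

\subsection{Local mean widths}

For a compact set $E$, write $h_E$ for its support function and $\ell(E)=\E h_E(G)$, where $G$ is a standard Gaussian vector.

\begin{lemma}\label{local}
Suppose that the uniform distribution on $K$ is isotropic. If a compact set $E\subset K$ lies in a ball of radius $\rho\ge\sqrt n$, then $\ell(E)\le Cn\sqrt{\log(e\rho/\sqrt n)}$.
\end{lemma}

\begin{proof}
Localize the uniform distribution with the control $S_s=(I+A_s)^{-1}$. The coefficients are smooth and bounded functions of $(\theta_s,Q_s)$, so the process exists for all times. Put
\[
b_s=\theta_s-Q_sa_s,\qquad\text{so that}\qquad db_s=(S_s-Q_sA_sS_s)\,dW_s .
\]

We first bound $h_K(b_s)$. For $z\in K$, the field $(z-x)p_s(x)$ has nonpositive outward flux through $\partial K$. The divergence theorem gives
\[
\ip z{b_s}\le n+\int\ip x{\theta_s-Q_sx}\,p_s(x)\,dx .
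\]
We have $d(\theta_s-Q_sx)=S_s\,dW_s-S_s^2(x-a_s)\,ds$. By the product rule, $p_s(x)(\theta_s-Q_sx)$ has no drift. It is a martingale starting at zero, since $K$ and the control are bounded. Therefore
\begin{equation}\label{virial}
\E h_K(b_s)\le n .
\end{equation}

Next we count large eigenvalues. Let $q\ge2$ be an integer, and work in an eigenbasis of $A_s$ with eigenvalues $\alpha_i$. Since $\alpha/(1+\alpha)^2\le1$, we have $\sum_k(H_k)_{ij}^2\le\alpha_i\alpha_j\sum_lT_{ijl}^2$. The term $-A_sS_s^2A_s$ only decreases $\Tr A_s^q$. Hence the drift of $\Tr A_s^q$ is at most
\[
\frac q2\sum_{i,j,l}\frac{\alpha_i^{q-1}-\alpha_j^{q-1}}{\alpha_i-\alpha_j}\,\alpha_i\alpha_jT_{ijl}^2
\le\frac{q^2}2\sum_{i,j,l}(\alpha_i^q+\alpha_j^q)T_{ijl}^2\le C_0q^2\Tr A_s^q,
\]
by \eqref{third}; the quotient is read as a derivative when $\alpha_i=\alpha_j$. So for $s\le t:=1/(12C_0q)$,
\[
\E\#\{i:\alpha_i>2\}\le2^{-q}ne^{C_0q^2s}\le ne^{-q/2}.
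\]
It follows that $d_t=\int_0^t(\frac13I-S_s)_+\,dW_s$ satisfies $\E|d_t|^2\le tne^{-q/2}$.

The martingale $b_s+d_s$ has diffusion matrix $\max(S_s,\frac13I)-Q_sA_sS_s$. Its singular values are at least $\frac13-t\ge\frac14$. Let $\psi$ be convex and Lipschitz, and put $u(s,y)=\E\psi(y+\frac14\sqrt{t-s}\,G)$. By It\^o's formula, $u(s,b_s+d_s)$ is a submartingale, so $\E\psi(\frac14\sqrt t\,G)\le\E\psi(b_t+d_t)$.

Take $\psi(y)=h_E(y)-\ip zy$, where $z$ is the center of the given ball. This function is $\rho$-Lipschitz and $\E b_t=0$. By \eqref{virial},
\[
\tfrac14\sqrt t\,\ell(E)\le n+\rho\sqrt{tn}\,e^{-q/4}.
\]
Choose $q=\lceil4\log(e\rho/\sqrt n)\rceil$.
\end{proof}

\begin{corollary}\label{cover}
Let $K$ have volume one and be in isotropic position. For every real $k\in(0,n]$, $K$ is a union of at most $e^k$ compact convex sets $E$, each with $\ell(E)\le Cn\sqrt{\log(en/k)}$.
\end{corollary}

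\begin{proof}
Since $L_K\le C$, we may replace $K$ by $K/L_K$. Put $\rho_j=2^j\sqrt n$. Sudakov's inequality says that a set $E$ is covered by $\exp(C\ell(E)^2/\rho^2)$ balls of radius $\rho$. By Lemma~\ref{local}, the part of $K$ in a ball of radius $\rho_{j+1}$ is therefore covered by $\exp(Cn(j+2)4^{-j})$ balls of radius $\rho_j$. Start from a ball containing $K$ and iterate. This covers $K$ by $\exp(C'n2^{-j})$ balls of radius $\rho_j$. Take $j=\lceil\log_2(C'n/k)\rceil$, intersect these balls with $K$, and apply Lemma~\ref{local} again.
\end{proof}

\section{Proofs of the main theorems}

Define $r_k(K)$ by
\[
r_k(K)^k=\frac{\kappa_{n-k}V_k(K)}{\binom nk\kappa_n}=\frac1{\kappa_k}\int|P_FK|\,dF,
\]
where the second equality is Kubota's formula. Recall that $\kappa_j^{1/j}$ is decreasing and of order $j^{-1/2}$. We also use Urysohn's inequality $|E|\le\kappa_n(\ell(E)/\E|G|)^n$.

\subsection{Proof of Theorem~\ref{t1}}

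Apply Proposition~\ref{wills} to the uniform density on $K/L_K$. Since $L_K\ge c$, rescaling and Steiner's formula give
\[
\sum_{j=0}^n(\sqrt{2\pi}\,\sigma)^jV_{n-j}(K)=\int e^{-\operatorname{dist}(y,K)^2/2\sigma^2}dy\le e^{C\sigma n}.
\]
Take $\sigma=j/n$. Then $V_{n-j}(K)\le(Cn/j)^j\le C^j\binom nj$, which is the second inequality in \eqref{main}. Equivalently,
\begin{equation}\label{top}
\kappa_n\,r_{n-j}(K)^{n-j}\le(C/\sqrt j)^j,\qquad1\le j\le n .
\end{equation}

For the first inequality, let $r=C\sqrt{n\log(en/k)}$ and $R=nr/k$. Corollary~\ref{cover} and Urysohn's inequality give
\[
\binom nk\kappa_n\,r_k(K)^kR^{n-k}\le|K+RB|\le e^k\kappa_n(R+r)^n\le e^{2k}\kappa_nR^n .
\]
Hence
\begin{equation}\label{bottom}
r_k(K)\le C\sqrt{n\log(en/k)},\qquad1\le k\le n .
\end{equation}
Since $\kappa_n/\kappa_{n-k}\le\kappa_n^{k/n}\le(C/\sqrt n)^k$, this proves the first inequality.

We turn to simplices. Among simplices of given volume, the regular one minimizes every $V_k$. This is a classical consequence of Steiner symmetrization along edges; see \cite{Had}. So let $\Delta=s\operatorname{conv}(e_0,\dots,e_n)$, where $s=(n!/\sqrt{n+1})^{1/n}\in[cn,n]$. Summing volume times external angle over the $k$-faces,
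\[
V_k(\Delta)=s^k\binom{n+1}{k+1}\frac{\sqrt{k+1}}{k!}\,\gamma_k,\qquad
\gamma_k=\P\Big\{\max_{1\le i\le n-k}g_i\le\frac{g_0}{\sqrt{k+1}}\Big\},
\]
with independent standard normal $g_i$.

For $j\le n/2$, use $\gamma_{n-j}\ge2^{-j-1}$ and $n!/(n-j)!\ge(n/2)^j$. This gives $V_{n-j}(\Delta)\ge c^j\binom nj$.

For $k\le n/2$, define $u\ge0$ by $\P\{g_0>u\}=k/n$. The tail $\P\{g_0>x\}$ is of order $e^{-x^2/2}/(1+x)$ for $x\ge0$. Thus
\[
\gamma_k\ge(1-k/n)^{n-k}\,\P\{g_0>u\sqrt{k+1}\}\ge c^k(1+u)^k(k/n)^{k+1}.
\]
Consequently $V_k(\Delta)\ge(c(1+u)n/k)^k$. Finally, $(1+u)^2\ge c\log(en/k)$ and $\binom nk\le(en/k)^k$. \qed

\subsection{Proof of Theorem~\ref{t2}}

By homogeneity, let $a=1$ and write $K_i=\lambda_iL_i$ with $|L_i|=1$. Put $w_i=\lambda_i\sqrt{\log(e/\lambda_i)}$.

Apply Corollary~\ref{cover} to $L_i$ with $k=\lambda_in$. The functional $\ell$ is Minkowski additive. So $\sum K_i$ is a union of at most $e^n$ sets $E$ with $\ell(E)\le Cn\sum_iw_i$. Urysohn's inequality gives $|\sum K_i|^{1/n}\le C\sum_iw_i$. Now $w_1\le1$, and $\sum_iw_i\le\sqrt{\log(em)}$ by Jensen's inequality. This proves \eqref{many}. Rotations preserve isotropic position, so it also proves \eqref{one} when $w\ge1$.

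Suppose that $w\le1$. We use the rotation formula
\begin{equation}\label{rot}
\E\Big|\sum_iU_iK_i\Big|=\kappa_n\sum_{k_1+\dots+k_m=n}\frac{n!}{k_1!\cdots k_m!}\prod_i\big(\lambda_ir_{k_i}(L_i)\big)^{k_i},
\end{equation}
in which factors with $k_i=0$ equal one. To see it, expand in mixed volumes. Averaging over $U_i$ produces a continuous, motion invariant valuation of $K_i$, homogeneous of degree $k_i$. By Hadwiger's characterization theorem \cite{Sch}, one may then replace $U_iK_i$ by $r_{k_i}(K_i)B$.

For $0<\lambda\le1$ and $k\ge1$, we have $\log(en/k)\le(1+\lambda n/k)\log(e/\lambda)$. So \eqref{bottom} gives, for $i\ge2$,
\[
\big(\lambda_ir_{k_i}(L_i)\big)^{k_i}\le(C\sqrt n\,w_i)^{k_i}\,e^{\lambda_in/2}.
\]
Group the terms of \eqref{rot} according to $k_1=n-j$. Use \eqref{top} for $L_1$, the bounds $\lambda_1\le1$ and $n!/(n-j)!\le n^j$, and the multinomial theorem for $k_2,\dots,k_m$. With $x=n(Cw)^{2/3}$, we get
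\[
\E\Big|\sum_iU_iK_i\Big|\le e^{nw/2}\sum_{j\ge0}\frac{(Cn^{3/2}w)^j}{j^{j/2}\,j!}
\le e^{nw/2}\sum_{j\ge0}\Big(\frac{x^j}{j!}\Big)^{3/2}\le e^{nw/2+3x/2}.
\]
Taking $n$th roots gives \eqref{one}. \qed

\subsection{Proof of Theorem~\ref{t3}}

Let $\mathbf G$ be a $k\times n$ standard Gaussian matrix, and let $F$ be its row space. Then $F$ is Haar distributed and independent of $\mathbf{GG}^T$, and
\[
|\mathbf GK|=\det(\mathbf{GG}^T)^{1/2}\,|P_FK| .
\]

\medskip\noindent\emph{Upper bound.} Let $|K|=1$. In isotropic position, Jensen's inequality and \eqref{bottom} give
\[
\Phi_k(K)\le\kappa_k^{1/k}r_k(K)\le C\sqrt{(n/k)\log(en/k)} .
\]
It remains to show that $\Phi_k(K)\le C\sqrt n$ for $k\le n/2$.

By the Rogers--Shephard and Bourgain--Milman inequalities, the polar body $D=(K-K)^\circ$ has $|D|^{1/n}\ge c/n$. Choose the position of $K$ so that $D$ is in isotropic position. By the slicing theorem, half of the volume of $D/|D|^{1/n}$ lies in $C\sqrt nB$. Hence $CnD$ has Gaussian measure at least $c_1^n$.

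With probability at least $c_1^{kn}$, all rows of $\mathbf G$ lie in $CnD$. On this event $\mathbf GK$ lies in a cube of side $Cn$. Next, $\det(\mathbf{GG}^T)$ is a product of $k$ independent $\chi^2$ variables, each with at least $n/2$ degrees of freedom. Their moments of order $-n/8$ give
\[
\P\{\det(\mathbf{GG}^T)\le(\varepsilon n)^k\}\le(C\varepsilon)^{kn/8}.
\]
For a small universal $\varepsilon$, this is at most $c_1^{kn}/2$. So $|P_FK|\le(C\sqrt n)^k$ with probability at least $c_1^{kn}/2$, and $\Phi_k(K)\le C\sqrt n$ follows.

\medskip\noindent\emph{Lower bound.} Put $p=\min\{k,\frac12\log(n/k)\}$. We have $|B_1^n|^{-1/n}\ge cn$ and $B_1^n\supset n^{-1/2}B$. Thus $\Phi_k(B_1^n)\ge c\sqrt{n/k}$, which is enough if $p<2$. Assume that $p\ge2$.

Let $g_1,\dots,g_n\in\R^k$ be the columns of $\mathbf G$. Consider the decreasing sequence of bodies
\[
D_j=\{x\in\R^k:\ |x|\le4,\ |\ip x{g_i}|\le1\text{ for }i\le j\},\qquad R_j=(|D_j|/\kappa_k)^{1/k}.
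\]
The event $\mathcal E=\{\frac n{16}I\le\mathbf{GG}^T\le4nI\}$ has probability at least $1/2$, by the standard bounds on Gaussian singular values. It is independent of $F$. On $\mathcal E$, the constraint $|x|\le4$ in $D_n$ is redundant, so $D_n=(\mathbf GB_1^n)^\circ$. The Bourgain--Milman inequality then gives $|P_FB_1^n|^{-1/k}\le C\sqrt{nk}\,R_n$ on $\mathcal E$. Hence
\[
\int|P_FB_1^n|^{-n}\,dF\le2\,(C\sqrt{nk})^{kn}\,\E R_n^{kn}.
\]
The theorem will follow once we show that
\begin{equation}\label{claim}
\E R_n^{kn}\le(C/\sqrt p)^{kn}.
\end{equation}

The idea is that a random slab rarely leaves a large body almost intact. Let $X$ be uniform on a symmetric convex body in $\R^k$ of volume at least $\kappa_kr^k$. Suppose that $\P\{|\ip Xy|>1\}\le e^{-p}$. Borell's lemma gives $\P\{|\ip Xy|>t\}\le e^{-pt/4}$ for $t\ge1$, and so $\|\ip Xy\|_p\le C$.

The Lutwak--Zhang inequality \cite{LZ} says that, among bodies of given volume, the ball maximizes the volume of $\{y:\|\ip Xy\|_p\le1\}$. For the ball of radius $r$ and $p\le k$, one has $\|\ip Xy\|_p\ge cr\sqrt{p/k}\,|y|$. Therefore the set of $y$ with $\P\{|\ip Xy|>1\}\le e^{-p}$ has volume at most
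\[
\delta:=\big(C_2/(r\sqrt p)\big)^k,
\]
where we take $C_2\ge1$. Its Gaussian measure is also at most $\delta$.

Fix $r\in[C_2/\sqrt p,\,4]$. Call step $j$ \emph{slow} if $R_{j-1}\ge r$ and $|D_j|\ge(1-e^{-p})|D_{j-1}|$. Given the past, a step is slow with probability at most $\delta\le1$. If $R_n\ge r$, then $|D_n|/|D_0|\ge(r/4)^k$. So the number of steps that are not slow is at most
\[
e^pk\log(4/r)\le ne^{-p}\log(4\sqrt p)=:m_0 ,
\]
where we used $e^{2p}\le n/k$. A union bound over the set of slow steps gives
\[
\P\{R_n\ge r\}\le2^n\delta^{\,n-m_0}\le2^n(4\sqrt p)^{km_0}\delta^n\le\big(C/(r\sqrt p)\big)^{kn},
\]
because $e^{-p}\log^2(4\sqrt p)$ is bounded. Finally, $R_n\le4$, and the interval $[C_2/\sqrt p,4]$ contains at most $C\log p\le C^k$ dyadic scales. Summing over them proves \eqref{claim}. \qed

\bigskip
\noindent{\bf Remark 1.}
To see that \eqref{one} is optimal, let the $L_i$ be simplices of volume one in arbitrary positions, and keep one term of \eqref{rot}. Theorem~\ref{t1} gives, for $j\le n/2$,
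\[
r_j(L_i)\ge c\sqrt{n\log(en/j)},\qquad\kappa_nr_{n-j}(L_i)^{n-j}\ge(c/\sqrt j)^j .
\]
For $m\ge2$ equal weights, with $m$ dividing $n$, the term $k_i=n/m$ is at least $(c\sqrt{\log m})^n$. For two weights $1-\varepsilon$ and $\varepsilon$, the term $k_2=j$ is at least
\[
e^{-2\varepsilon n}\Big(c\,\varepsilon\,(n/j)^{3/2}\sqrt{\log(en/j)}\Big)^j .
\]
Take $j=\lfloor c'w^{2/3}n\rfloor$ with $c'$ small. If $\varepsilon$ is small and $n$ is large, this term is at least $\exp(c''w^{2/3}n)$. We make no claim that the orders are optimal when the rotations are chosen jointly, depending on all the bodies.

\medskip
\noindent{\bf Remark 2.}
The exponent $2/3$ in Corollary~\ref{ent} cannot be increased. Let $X$ be uniform on $[-\sqrt3,\sqrt3]^n$, and let $Y_i=(X_i-\sqrt3+\delta)_+$ for small $\delta>0$. Then $h(X+Y)-h(X)$ is of order $\delta n$, while $\E|Y|^2$ is of order $\delta^3n$.

\end{document}
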